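\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Bh}{\mathrm{Bh}}
\newcommand{\eps}{\varepsilon}
\title{Local equations guide a linear-time algorithm past the clustering transition of random K-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Simulations indicate that algorithms guided by local equations solve random 3-SAT beyond its clustering transition $\alpha_d$. Recent proofs reach this transition for sufficiently large clause length $K$. We prove that it can be crossed for every $K\ge3$: there is a $\delta_K>0$ such that a randomized algorithm finds solutions in linear time up to density $\alpha_d+\delta_K$. The algorithm combines a stochastic dynamics that reproduces the local statistics of Belief Propagation with a decimation guided by whitening. The margin comes from a new property of the local equations: their non-reconstructible fixed points whiten at a rate that stays uniform up to $\alpha_d$. It follows that clustering strictly precedes unsatisfiability for all $K\ge3$. The constant $\delta_K$ is not explicit.
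\end{abstract}

A random K-SAT formula has $N$ Boolean variables and $M=\lfloor\alpha N\rfloor$ independent clauses, each with $K$ distinct uniform variables and fair signs. The cavity method locates a clustering transition $\alpha_d$, where a typical solution develops point-to-set correlations, and a threshold $\alpha_s$, where solutions disappear. For $K=3$ the numerical values are $\alpha_d\approx3.86$ and $\alpha_s\approx4.267$ \cite{KMRSZ,MRS}.

In experiments, algorithms do not stop at $\alpha_d$. Focused Metropolis Search (FMS) works close to $\alpha_s$ \cite{Seitz}. Machado, Gonz\'alez-Garc\'ia and Mulet \cite{MGM} described this behavior with a local closure of the master equation, the Conditional Dynamic Approximation (CDA). They also turned its marginals into a decimation algorithm that succeeds up to $\alpha\approx4.05$ in random 3-SAT. Their evidence that local equations can lead an algorithm past $\alpha_d$ is numerical and concerns $K=3$.

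Proofs have not gone this far. For $K=3$, the best guarantee we know is $\alpha<3.52$ \cite{KKL,HS}. For large $K$, Coja-Oghlan's algorithm reaches $\alpha_d$ to leading order \cite{CO}. Wang, Yin, Yu and Zhang recently located the transition for large $K$ \cite{WYYZa}. The same authors \cite{WYYZb}, and Galanis, \v{S}tefankovi\v{c} and Zhang \cite{GSZ}, then gave polynomial-time samplers at every density below it, again for sufficiently large $K$.

In this work we cross the transition for every $K\ge3$, in linear time. The main difficulty is uniformity. An assignment with few nearly frozen variables can absorb some additional clauses, but this number might shrink to zero as $\alpha\uparrow\alpha_d$. We show that it does not. The closest precedent is the theorem of Sly and Zhang \cite{SZ} that reconstruction precedes freezing for colorings with many colors. Here there is no large parameter, and the marginals are not uniform.

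\section{Local equations}

Near a typical variable $o$, the formula is a Poisson tree. Give $o$ a virtual parent clause, and set $x_j=1$ when the variable $j$ does not satisfy its parent clause and $x_j=0$ otherwise. The child clauses of $j$ form two sets: $\partial^+j$, satisfied by $j$ when $x_j=1$, and $\partial^-j$, satisfied by $j$ when $x_j=0$. Their sizes are independent Poisson variables of mean $\Lambda=\alpha K/2$. Each clause has $K-1$ children. The Belief Propagation (BP) equations are
\begin{equation}\label{eq:BP}
h_j=\ln\frac{q_j}{1-q_j}=\sum_{a\in\partial^+j}u_a-\sum_{a\in\partial^-j}u_a,\qquad u_a=-\ln\Big(1-\prod_{i\in a}q_i\Big),
\end{equation}
where the product runs over the children of $a$.

A \emph{fixed point} is a law $\pi$ for $q\in(0,1)$ that Eq.~\eqref{eq:BP} preserves when its inputs are independent. It defines a Markov measure on the tree. Draw independent $q_j\sim\pi$ at depth $r$, give those spins the weights $q_j$ and $1-q_j$, and condition on all the real clauses above them. These measures are consistent in $r$. Given the tree and its messages, let $P^x_r$ be the law of the spins at depth $r$ when $x_o=x$. The fixed point is \emph{non-reconstructible} if $\E\|P_r^1-P_r^0\|_{\rm TV}\to0$. We set
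\begin{equation}\label{eq:ad}
\alpha_d=\sup\{\alpha\le2^K:\ \text{some fixed point at density $\alpha$ is non-reconstructible}\}.
\end{equation}
This is the tree criterion of Refs.~\cite{KMRSZ,MRS}. Taking the supremum avoids any assumption of uniqueness or monotonicity. Appendix~\ref{app:graph} shows that $\alpha_d$ is at least the threshold defined on finite formulas in Refs.~\cite{WYYZb,GSZ}.

The second equation describes whitening \cite{Seitz,Sem,BDSZ}. Call $j$ $0$-frozen if $x_j=1$. Call it $(r+1)$-frozen if all the children of some $a\in\partial^+j$ are $r$-frozen, and \emph{frozen} if it is $r$-frozen for every $r$. The probability of being $r$-frozen, given $x_j=1$, obeys
\begin{equation}\label{eq:white}
p_j^{(0)}=1,\qquad p_j^{(r+1)}=1-\prod_{a\in\partial^+j}\Big(1-\prod_{i\in a}q_ip_i^{(r)}\Big).
\end{equation}
The spins at depth $r$ reveal whether $o$ is $r$-frozen. Hence $\|P^1_r-P^0_r\|_{\rm TV}\ge p_o^{(r)}$.

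Now let $\sigma$ satisfy a finite formula $\Phi_0$. A variable \emph{supports} a clause if it provides its only true literal. Let $V_0$ be the set of all variables. Let $V_{r+1}$ contain those that support a clause whose other variables lie in $V_r$. On the tree, the root belongs to $V_r$ with probability at most $2\E p^{(r)}$.

\section{Two algorithms}

{\bf The rewiring dynamics} looks for an assignment with the local statistics of a fixed point. Cut each edge of the factor graph into a \emph{slot}, on the clause side, and a \emph{half-edge}, on the variable side. Both carry a \emph{type}, which records a neighborhood of the edge of fixed depth. Appendix~\ref{app:table} builds a finite table from $\pi$. It declares most clauses \emph{usable}, gives each variable a spin law $m_v$, and gives each usable clause a strictly positive law $\mu_a$ with marginals $m_v$.

A state consists of a set $\cA$ of active usable clauses, an attachment $G$ of their slots to distinct half-edges of the same types, and an assignment $\sigma$. Let $n_{\tau,s}$ count the half-edges of type $\tau$ whose variable has spin $s$, and let $f_{\tau,s}$ count the free (unattached) ones among them. The weight of the state is
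\begin{equation}\label{eq:planted}
P^*_{\cA}(G,\sigma)=\prod_vm_v(\sigma_v)\prod_{a\in\cA}\mu_a(\sigma_a)\prod_{\tau,s}\frac{f_{\tau,s}!}{n_{\tau,s}!}.
\end{equation}
This is the probability of $(G,\sigma)$ in a planted model. Draw the spins from the $m_v$ and a pattern from each $\mu_a$, and attach each slot to a uniform free half-edge with the right type and spin. The total mass is at most one, because half-edges may run out.

\begin{algorithm}[H]
\caption{Rewiring dynamics, with parameters $\theta,r,T$}
\begin{algorithmic}[1]
\State Compute the types. Let $M'$ be the number of usable clauses, all initially inactive.
\State Draw a schedule of $\lceil TM'\ln(2/\theta)\rceil$ steps. With probability $1-1/T$, a step is a block update. Otherwise it picks a uniform usable clause and makes it active with probability $1-\theta$, inactive with probability $\theta$.
\State Attach the finally active clauses as in the input. Read the schedule backward to define $G$ at all earlier steps: undo an activation by detaching the clause, and a deactivation by attaching it to uniform free half-edges of its types.
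\State Draw $\sigma$ from $\prod_vm_v$ and read the schedule forward.
\State At a block update, pick a uniform variable. Resample the spins at distance less than $r$ from it in $G$, using the conditional law of $P^*_\cA$.
\State At an activation, resample the $K$ such blocks around the variables of the new clause, using the old graph for distances and the new weight for the law.
\State \Return $\sigma$ and the subformula $\Phi_0$ of active clauses that it satisfies.
\end{algorithmic}
\end{algorithm}

Inserting clauses gradually is an established idea \cite{KK,WYYZb,GSZ}. Here the deactivations are equally important, since they remove the entropy errors that the insertions create.

{\bf Whitening-guided decimation} turns this output into a solution of the whole formula $\Phi$.

\begin{algorithm}[H]
\caption{Whitening-guided decimation, with parameter $R$}
\begin{algorithmic}[1]
\State Compute $V_1,\dots,V_R$ for $(\Phi_0,\sigma)$, and $t(i)=\max\{r\le R:i\in V_r\}$.
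\State Let $Z$ consist of $V_R$ and all the variables of the clauses of $\Phi\setminus\Phi_0$. Set $U=Z$.
\State While some $i\in U$ supports a clause of $\Phi_0$ containing $j\notin U$ with $t(j)<t(i)$, add $j$ to $U$.
\State Fix the variables outside $U$ to their values in $\sigma$ and reduce $\Phi$.
\State Solve the reduced formula by repeatedly setting a pure literal to true.
\end{algorithmic}
\end{algorithm}

\section{Results}

Arithmetic operations and random choices have unit cost, and $K$ is fixed.

\begin{theorem}\label{thm:main}
For every $K\ge3$ there are $\delta_K>0$ and a randomized algorithm with the following property. For every $\alpha\le\alpha_d+\delta_K$ and $\eps>0$ there is a $C$ such that, for all large $N$, the algorithm solves a random K-SAT formula of density $\alpha$ within $CN$ steps with probability at least $1-\eps$. In particular, it succeeds within $N\ln N$ steps with probability tending to one, and $\alpha_d<\alpha_s$.
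\end{theorem}

The theorem rests on three statements. The first supplies the margin.

\begin{proposition}[Uniform whitening]\label{prop:white}
For every $K\ge3$ and $\eps>0$ there is an $R_0$ such that $\E p^{(R_0)}\le\eps$ for every non-reconstructible fixed point at every density $\alpha\le2^K$.
\end{proposition}

If this failed, a limit of such fixed points would have frozen variables. Errors in deciding which variables are frozen travel along chains of clauses, and the expected number of these chains cannot grow exponentially. The soft information beside a chain also helps to reveal the values on it. This gain makes the errors strictly subcritical, so all nearby fixed points are reconstructible. Appendices~\ref{app:fields} and~\ref{app:white} give the proof.

\begin{proposition}\label{prop:rewire}
Let $\pi$ be non-reconstructible at density $\alpha\le2^K$, and fix $R\ge1$ and $\delta>0$. There are a table and a $\theta>0$ such that, for every $\eps>0$, suitable constants $r,T$ and all large $N$, the following holds with probability at least $1-\eps$. On a random formula of density $\alpha$, Algorithm~1 runs in time $O(N)$, leaves at most $\delta N$ clauses outside $\Phi_0$, and gives $|V_R|\le(2\E p^{(R)}+\delta)N$.
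\end{proposition}

This is proved in Appendices~\ref{app:KS}--\ref{app:entropy}. The last statement is proved in Appendix~\ref{app:dec}.

\begin{proposition}\label{prop:dec}
Fix $R_0$, let $R$ be large enough, and put $\xi=\exp(-2^{R-R_0})$. With probability tending to one, a random formula $\Phi$ of density at most $2^K+1$ has the following property. For every assignment $\sigma$ and every subformula $\Phi_0$ satisfied by $\sigma$ with $|Z|\le\xi N$, Algorithm~2 solves $\Phi$ in time $O(N)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\Lambda_0=K2^{K-1}\ge12$. Proposition~\ref{prop:white} gives an $R_0$ with $\Lambda_0\E p^{(R_0)}\le1/e$ for all non-reconstructible fixed points. By Eq.~\eqref{eq:white}, $\Lambda_0\E p^{(r+1)}\le(\Lambda_0\E p^{(r)})^2$. With $R$ and $\xi$ as in Proposition~\ref{prop:dec}, we get $2\E p^{(R)}\le\xi/6$.

Set $\delta=\xi/(4K)$, which depends only on $K$. Choose a non-reconstructible fixed point at a density $\alpha'>\alpha_d-\delta/2$. Pad the input with random clauses up to density $\alpha'+\delta$, and run Algorithm~1 on the first $\lfloor\alpha'N\rfloor$ clauses. When the conclusion of Proposition~\ref{prop:rewire} holds,
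\[
|Z|\le(\xi/6+\delta)N+K(2\delta N+1)<\xi N,
\]
so Algorithm~2 succeeds. The table does not depend on $\eps$, and a solution can be checked. We therefore try the pairs $(r,T)$ in a fixed order until one works. This proves the theorem with $\delta_K=\delta/2$.
\end{proof}

\section{Discussion}

The clustering transition is not the algorithmic threshold of random K-SAT for any $K\ge3$. This turns the qualitative finding of Ref.~\cite{MGM} into a theorem and extends it to every clause length. It also passes the range in which Refs.~\cite{WYYZb,GSZ} find solutions, although we do not sample uniformly as they do. Our solutions differ on a small set of variables from an assignment whose local statistics approximate a measure without point-to-set correlations. This supports the view of Ref.~\cite{MGM} that local statistics can describe solutions found above $\alpha_d$.

The result has three limits. First, $\delta_K$ and the table come from compactness arguments, so we give no value for them and do not claim to reach the experimental density $4.05$. Second, the value $3.86$ for $\alpha_d$ remains a numerical estimate. Third, our algorithm is neither FMS nor CDA-guided decimation. Proving that either of those crosses $\alpha_d$ remains open.

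\appendix

\section{The fields stay bounded}\label{app:fields}

Throughout the appendixes, $\alpha\le2^K$ and $\Lambda_0=K2^{K-1}$. Write $h=A-B$ for the two sums in Eq.~\eqref{eq:BP}, and put $g=-\ln(1-q)$. The law of $h$ is symmetric, and
\[
h^+\le g\le h^++\ln2\le A+\ln2,\qquad \min_ig_i-\ln(K-1)\le u\le\min_ig_i .
\]
For a fixed point, define the scale $L=\inf\{t\ge1:\Prob(g>t)\le1/(4\Lambda_0)\}$.

\begin{lemma}\label{lem:mom}
There is a $\gamma_0=\gamma_0(K)>0$ such that $\E e^{\gamma_0g/L}\le2$. All exponential moments of $g$ and $|h|$ are finite.
\end{lemma}

\begin{proof}
Choose $\gamma_0$ with $\gamma_0+\Lambda_0(e^{\gamma_0}-1)\le1/4$, and let $y(t)=\E e^{\gamma_0\min(g,t)/L}-1$. Since $K\ge3$, we have $u\le\min(g_1,g_2)$. Split according to whether $g_2>L$. The Poisson exponential formula gives
\[
\ln(1+y)\le\gamma_0+\Lambda_0\big(e^{\gamma_0}-1+y\,\Prob(g>L)\big)\le(1+y)/4 .
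\]
This excludes $y=1$. As $y$ is continuous and $y(0)=0$, it stays below one. Finally, if $\E e^{\gamma g}<\infty$, then $\E e^{2\gamma u}\le(\E e^{\gamma g})^2<\infty$, and so $\E e^{2\gamma g}<\infty$.
\end{proof}

\begin{lemma}\label{lem:tight}
The scale $L$ is bounded over all non-reconstructible fixed points.
\end{lemma}

\begin{proof}
Suppose $L\to\infty$ along a sequence. By Lemma~\ref{lem:mom} we may assume that the densities converge to some $\alpha$, and that $h/L$ converges in law, with its first moment, to a variable $\bar h\not\equiv0$. The limit solves $\bar h=\bar A-\bar B$ with clause messages $\bar u=\min_{i<K}\bar h_i^+$.

\emph{The limit has no atoms away from zero.} For bounded odd $\psi$, the Mecke formula for Poisson sums gives
\begin{equation}\label{eq:mecke}
\E[h\psi(h)]=\alpha\,\E\sum_{j=1}^Ku_j\psi(u_j-h_j).
\end{equation}
Here $h_1,\dots,h_K$ are independent, and $u_j$ is computed from those with index other than $j$. Take $\psi(y)=\tanh(y/2)$. Condition $K$ spins with fields $h_j$ on satisfying their clause. Then $\psi(u_j-h_j)$ is the mean of the sign that is $+1$ when literal $j$ is true. If all the $\bar h_j$ are positive, exactly one literal is true in the limit, so these means add up to $2-K$. Dividing by $L$ and passing to the limit, we obtain
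\begin{equation}\label{eq:euler}
\E|\bar h|=\alpha\,\E\big[\bar h_{(2)}^+-(K-1)\bar h_{(1)}^+\big],
\end{equation}
where $\bar h_{(1)}\le\bar h_{(2)}\le\cdots$ are the order statistics.

Eq.~\eqref{eq:mecke} also holds for the limiting recursion, with $\psi={\rm sign}$ and ${\rm sign}(0)=0$. Its integrand equals that of Eq.~\eqref{eq:euler}, except when $k\ge2$ fields tie at a positive minimum. In that case it is larger by $(k-2)\bar h_{(1)}$. Thus $K\ge3$ fields never tie at a positive value, and $\bar h$ has no nonzero atom.

\emph{The limit is stable.} Put $m=K-1$, $c=\alpha K2^{-m}$, $G(t)=\Prob(|\bar h|>t)$ and $G_0=G(0)$. The number of nonzero incoming messages is Poisson with mean $\nu=cG_0^m$. They cannot cancel exactly, so $G_0=1-e^{-\nu}$. Eq.~\eqref{eq:euler} reads
\[
\int_0^\infty G\,dt=c\int_0^\infty G\,\phi(G)\,dt,\qquad\phi(y)=y^{m-1}\Big(1-\frac{my}{m+1}\Big).
\]
The function $\phi$ increases on $[0,1-m^{-2}]$. If $\nu\le2\ln m$, it follows that $c\phi(G_0)\ge1$, that is,
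\[
\frac1{1-e^{-\nu}}-\frac1\nu\ge\frac m{m+1}.
\]
The left side increases with $\nu$, and the inequality fails at $\nu=2\ln m$ because $2\ln m<m-1/m$. Hence $\nu>2\ln m$, and
\begin{equation}\label{eq:lambda}
\lambda:=\Lambda m\,(G_0/2)^{m-1}e^{-\nu}=\frac{m\nu}{e^\nu-1}<\frac{2m\ln m}{m^2-1}<1 .
\end{equation}

\emph{Frozen variables exist at finite $L$.} Call $j$ large if $h_j>\eps L$, and call a clause strong if all its children are large. With $z^{(r)}=1-p^{(r)}$, Eq.~\eqref{eq:white} gives
\[
z_o^{(r+1)}\le\prod_{a\in\partial^+o\ \rm strong}\ \sum_{j\in a}\big(z_j^{(r)}+e^{-\eps L}\big).
\]
Let $w(t)=e^{\beta\min(t,t_0)}$ and $d_r=\E[w(h/L)z^{(r)};\,h>\eps L]$, so $d_0=0$. We split $d_{r+1}$ by the number of strong clauses in $\partial^+o$.

With none, the contribution is at most $e^{\beta t_0}\Prob(h>\eps L,\text{ no strong clause in }\partial^+o)$. This vanishes when $L\to\infty$ and then $\eps\to0$. With at least two, it is at most $e^{\beta t_0}[\Lambda m(d_r+e^{-\eps L})]^2$.

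With exactly one, label its children so that the term considered is $z_1^{(r)}$. Let $A'$ be the sum of the other messages in $\partial^+o$. Since $h_o\le\min(h_1,h_2)+\ln2+A'-B$, we have $w(h_o/L)\le\Xi\,w(h_1/L)$, where
\[
\Xi=\exp\Big(\beta\min\big\{t_0,\ (\ln2+A'-B\,\mathbf 1\{h_2\le t_0L\})/L\big\}\Big).
\]
This factor is bounded and independent of the subtree of child $1$. The coefficient of $d_r$ is therefore at most
\[
\Lambda m\,\E[\Xi;\ h_2,\dots,h_m\text{ large, no other strong clause in }\partial^+o].
\]
It tends to $\lambda$ when $L\to\infty$, then $\eps\to0$, then $\beta,t_0\to\infty$.

Fix $\beta$ and $t_0$, and then take $\eps$ small and $L$ large. We obtain $d_{r+1}\le\lambda'd_r+Cd_r^2+\eta$, with $\lambda'<1$ and $C$ fixed and $\eta$ arbitrarily small. So $d_r\le2\eta/(1-\lambda')$ for all $r$, while $\Prob(h>\eps L)$ is close to $G_0/2$. Hence $\inf_r\E p^{(r)}>0$, which implies reconstruction.
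\end{proof}

\section{Uniform whitening}\label{app:white}

We prove Proposition~\ref{prop:white}. Bhattacharyya bounds are standard in density evolution \cite{RU}, and our way of obtaining a strict gain is in the spirit of the enhancement argument of Ref.~\cite{AG}.

Suppose that non-reconstructible fixed points $\pi_n$ satisfy $\E p^{(n)}\ge\eps$. By Lemmas~\ref{lem:mom} and~\ref{lem:tight}, a subsequence converges to a fixed point $\pi$. Under $\pi$, the limit $p=\lim_rp^{(r)}$ has $\E p\ge\eps$. Choose $R_n\to\infty$ so slowly that, for every fixed $k$, the triple $(q,p^{(R_n)},p^{(R_n+k)})$ under $\pi_n$ converges in law to $(q,p,p)$ under $\pi$.

\subsection*{A recursion for imperfect certificates}

Write $\Bh(P,Q)=\int\sqrt{dP\,dQ}$. Append an independent uniform variable to the spins at depth $r$. For $y\in[0,1]$, let
\[
b_r(y)=\min\big\{\Bh(P^1_r|_S,P^0_r):\ P^1_r(S)=y\big\}.
\]
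The minimum is attained by a set of smallest likelihood ratios $dP^0_r/dP^1_r$. Consequently:
\begin{itemize}
\item $b_r(y)\le\Bh(P',P^0_r)$ for every measure $P'\le P^1_r$ of mass $y$;
\item $b_r(y')\le b_r(y)+\sqrt{y'-y}$ for $y'\ge y$;
\item $b_r(y)\ge y-\|P^1_r-P^0_r\|_{\rm TV}$.
\end{itemize}
Under $\pi_n$, put $d_r=\E\,b_r(p^{(R_n)})$. Then $d_0=0$, and non-reconstruction gives $\liminf_rd_r\ge\eps$ for large $n$. We show instead that $d_r$ stays small along the multiples of some $k$.

Consider the leaves $j$ of the tree of depth $k$. Let $S_j$ be the optimal set for the observation $r$ levels below $j$, and let $b_j$ be its value. \emph{Flag} $j$ if $x_j=1$ and this observation lies in $S_j$. Flag an inner variable if some clause in its $\partial^+$ has all its children flagged. The flags have the same joint law with the top spins as the indicators of being $R_n$-frozen at the leaves. So the root is flagged with probability $p_o^{(R_n+k)}$ when $x_o=1$, and never when $x_o=0$.

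Let $P'$ be the part of $P^1_{r+k}$ where the root is flagged. Decompose $P'$ and $P^0_{r+k}$ according to their sets of flagged leaves, $F$ and $F'$, and use the subadditivity of $\Bh$. Necessarily $F\ne F'$. Where two pieces overlap, a leaf of $D=F\triangle F'$ has its observation in $S_j$. Its spin is then $1$ in one piece and $0$ in the other, and it contributes the factor $b_j$. By Cauchy--Schwarz, all the terms with a given $D$ add up to at most $\prod_{j\in D}b_j$. For $D=\{j\}$ they add up to at most $\kappa_jb_j$, where
\[
\kappa_j=\sum_{F'}\sqrt{\Prob(F',x_j=1\mid x_o=1)\,\Prob(F',x_j=0\mid x_o=0)}\le1 .
\]
This sum is over the flag patterns of the other leaves for which $j$ is pivotal for the root flag. We will bound $\kappa_j$ by a $\kappa_j^*\le1$ that is independent of the subtree of $j$. If $n_k$ is the number of leaves, it follows that
\begin{equation}\label{eq:brec}
d_{r+k}\le\E\sqrt{p^{(R_n)}-p^{(R_n+k)}}+d_r\,\E\sum_j\kappa_j^*+\E[n_k^2]\,d_r^2 .
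\end{equation}
For the last term we used $b_r\le1$: given $n_k$, the sets with $|D|\ge2$ contribute at most $\min\{1,\sum_{i\ge2}(n_kd_r)^i/i!\}\le(n_kd_r)^2$.

\subsection*{The weight of a chain}

A pivotal leaf lies at the end of a path $o=j_0,\dots,j_k=j$ through $\partial^+$ clauses. The $K-2$ side children of each path clause must be flagged, and no side clause in $\partial^+j_i$ may have all its children flagged. The path spins are then all $1$ in the first probability above, and all $0$ in the second.

In this paragraph $p$ denotes the flag probability of a side variable, given that its spin is $1$. Let $Q_i=\prod q$ and $\hat Q_i=\prod qp$, over the side children of the $i$-th path clause. At $j_i$, let $\Pi_\pm=\prod_a(1-\prod q)$ and $\hat\Pi_\pm=\prod_a(1-\prod qp)$, over its side clauses in $\partial^\pm$. The two values of this spin have weights $W_i^1=\Pi_-$ and $W_i^0=\Pi_+$. Let $W_i^x(\omega)$ be the part of $W_i^x$ where the children of the side clauses have flag pattern $\omega$. Summing over the patterns with no fully flagged clause, set
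\[
N_i^1=\sum_\omega W_i^1(\omega)=\Pi_-\hat\Pi_+,\quad
N_i^0=\sum_\omega W_i^0(\omega)=\Pi_+\hat\Pi_-,\quad
\rho_i=\frac{\sum_\omega\sqrt{W^1_i(\omega)W^0_i(\omega)}}{\sqrt{N_i^1N_i^0}}\le1 .
\]
For an interval $I$ of path variables, with $I'$ the clauses between them, define
\[
Z_I=\sum_x\prod_{i\in I}W_i^{x_i}\prod_{i\in I'}\big(1-Q_i\mathbf 1\{x_{i-1}=0,x_i=1\}\big),\qquad
F^x_I=\frac1{Z_I}\prod_{i\in I}N_i^x\prod_{i\in I'}\hat Q_i .
\]
Take $I=[1,k-1]$. The partition function given $x_o=x$ is at least $W_0^x(1-Q_1)^{1-x}(1-Q_kq_j)Z_I$. Also $\sqrt{q_j(1-q_j)}\le(1-Q_kq_j)/\sqrt{1-Q_k}$. Merging the patterns $F'$ that give the same side flags can only increase $\kappa_j$. Therefore
\[
\kappa_j\le\kappa_j^*:=\min\Big\{1,\ \sqrt{\frac{F_I^1F_I^0}{(1-Q_1)(1-Q_k)}}\ \prod_{i\in I}\rho_i\Big\}.
\]
This is a bounded continuous function of the side data. So $\E\sum_j\kappa_j^*$ converges to its value under $\pi$, where flagged means frozen. We now work under $\pi$.

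Reversing the path and exchanging $\partial^+$ with $\partial^-$ swaps $F^1$ and $F^0$ and preserves the $\rho_i$. Put $D_0=\Lambda(K-1)$. By the Mecke formula and Lemma~\ref{lem:mom},
\begin{equation}\label{eq:ak}
\E\sum_j\kappa_j^*\le C\,a_{k-2},\qquad a_k:=D_0^k\,\E\Big[F^1_{[0,k]}\prod_{i=0}^k\rho_i\Big].
\end{equation}

\subsection*{Chains are strictly subcritical}

We claim that $\sum_ka_k<\infty$. Fix $r$, and replace $p$ by $p^{(r)}$ in the factor $\hat\Pi_+$ of $N_i^1$, leaving $\rho_i$ unchanged. Mark the resulting quantities with a tilde. They increase to the original ones as $r\to\infty$.

The number $f_k=D_0^k\,\E\tilde F^1_{[0,k]}$ is the expected number of paths of length $k$ with three properties. All path spins are $1$, all side children of the path clauses are frozen, and no side clause in any $\partial^+j_i$ has all its children $r$-frozen.

There is at most one such path of length $k+r+1$ whose last $r+1$ variables have no side clauses. Indeed, no path variable is frozen. For $i\le k$, the next clause is the only one in $\partial^+j_i$ whose children are all $r$-frozen. For $i>k$ it is the only clause. In both cases, the next variable is its only child that is not frozen.

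Dropping constraints gives $Z_{I\cup J}\le Z_IZ_J$ for adjacent intervals. Hence
\[
f_k\,\big(D_0\,\E[\hat Q]\,e^{-2\Lambda}/2\big)^{r+1}\le1,
\]
and $f_k$ is bounded in $k$.

Now insert $1=\rho_i+(1-\rho_i)$ at each variable. Keep the terms in which the factors $1-\rho_i$ sit at nonadjacent interior variables, and cut the chain on both sides of each. For $z<1$ this gives
\[
\infty>\sum_kf_kz^k\ge\sum_{l\ge0}(\tilde cz^2)^l\Big(\sum_k\tilde a_kz^k\Big)^{l+1},\qquad
\tilde c=(D_0\,\E\hat Q)^2\ \E\frac{(1-\rho)\tilde N^1}{W^0+W^1}.
\]
Thus $\sum_k\tilde a_k\le1/\tilde c$. By monotone convergence, the same holds without tildes.

It remains to see that $\rho<1$ with positive probability. Suppose there is a single side clause, lying in $\partial^-$, with a child $l$ such that $p_l>0$. Then
\[
\frac{W^1(\omega)}{W^0(\omega)}=1-\prod_{i\notin\omega}\frac{q_i(1-p_i)}{1-q_ip_i},
\]
and each factor lies in $(0,1)$. As $K\ge3$, both $\omega=\emptyset$ and $\omega=\{l\}$ occur in the sum, and their ratios differ. So $\rho<1$, which proves the claim.

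By Eq.~\eqref{eq:ak}, we can fix $k$ with $\E\sum_j\kappa_j^*\le2/3$ under $\pi_n$ for all large $n$. The first term of Eq.~\eqref{eq:brec} tends to zero with $n$. Starting from $d_0=0$, we get $\sup_id_{ik}\to0$. This contradicts $\liminf_rd_r\ge\eps$. \qed

\section{Propagation of weak information}\label{app:KS}

We use $\Delta(P,Q)=\frac12\sum(P-Q)^2/(P+Q)$ and $H^2(P,Q)=\sum(\sqrt P-\sqrt Q)^2$. They satisfy $\Delta\le H^2\le2\Delta$ and $\Delta\le\|P-Q\|_{\rm TV}\le\sqrt\Delta$.

For two spins $o$ and $j$, let $\gamma_j=\tanh(|\ln{\rm OR}|/4)$, where OR is the odds ratio of their joint law. It does not depend on the fields at $o$ and $j$. It bounds the change in the conditional probability of either spin when the other is flipped, and hence it bounds their correlation.

\begin{lemma}\label{lem:leaf}
Let a root spin and $n$ leaf spins have any joint law. Observe the leaves through independent channels $(P_j^+,P_j^-)$, with $\Delta_j=\Delta(P_j^+,P_j^-)$. Let $\Delta_o$ be the same quantity for the channel from the root to all the observations, and let $c_j=\Prob(s_j=+\mid s_o=+)-\Prob(s_j=+\mid s_o=-)$. Then, for an absolute constant $C_0$,
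\[
\tfrac12\sum_jc_j^2\Delta_j-\tfrac14\sum_{j\ne l}\Delta_j\Delta_l\ \le\ \Delta_o\ \le\ C_0\sum_j\gamma_j^2\Delta_j+C_0n^4\sum_{j\ne l}\Delta_j\Delta_l .
\]
\end{lemma}

\begin{proof}
Take $s_o$ uniform. Write $P_j^\pm=(1\pm\xi_j)\bar P_j$. Under $\prod_j\bar P_j$ the $\xi_j$ are independent and centered, with variances $\Delta_j$.

Under the true law, $\E[\xi_j\mid s_j]=s_j\Delta_j$ and $\E\xi_j^2\le2\Delta_j$. For the lower bound, use $\Delta_o\ge2\E[s_oS]-\E S^2$ with $S=\frac12\sum_jc_j\xi_j$.

For the upper bound, we integrate $(\sqrt{f^+}-\sqrt{f^-})^2$ under $\prod_j\bar P_j$, where $f^\pm=\E[\prod_j(1+s_j\xi_j)\mid s_o=\pm]$. Call $j$ large if $|\xi_j|>1/(4n)$. There are three cases.
\begin{itemize}
\item If no leaf is large, then $f^\pm\ge3/4$ and $f^+-f^-=2\sum_jc_j\xi_j+O(\sum_{j\ne l}|\xi_j\xi_l|)$. Orthogonality and $|c_j|\le\gamma_j$ give a bound of the required form.
\item If only $j$ is large, then $f^\pm=f_j^\pm\,(1+O(\sum_{l\ne j}|\xi_l|))$, where $f_j^\pm\le2$ is the density for the observation of $j$ alone. That observation has $\Delta\le c_j^2\Delta_j/(1-|\E s_j|)\le2\gamma_j^2\Delta_j$. The error contributes $O(n^3\Delta_j\sum_{l\ne j}\Delta_l)$.
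\item Two leaves $j,l$ are both large with probability $O(n^4\Delta_j\Delta_l)$ under either value of $s_o$.\qedhere
\end{itemize}
\end{proof}

The next lemma is a Kesten--Stigum bound \cite{KS} for the tree with random messages.

\begin{lemma}\label{lem:KS}
For a non-reconstructible fixed point, let $\chi_\ell=\E\sum_j\gamma_j^2$, summed over the variables at depth $\ell$. Then $\limsup_\ell\chi_\ell^{1/\ell}\le1$.
\end{lemma}

\begin{proof}
Assume $\alpha>0$. Let $v=q(1-q)$, $\Delta^{(r)}=\Delta(P^1_r,P^0_r)$ and $e_r=\E[v^2\Delta^{(r)}]$. The sequence $e_r$ is positive and decreases to zero. By H\"older's inequality and Lemma~\ref{lem:mom}, $\E\Delta^{(r)}\le Ce_r^{3/4}$.

Let $\beta_j=|\Prob(x_o=1\mid x_j=1)-\Prob(x_o=1\mid x_j=0)|$, and let $Q_i$ be the side products along the path to $j$. Computing the covariance in two ways gives $v_o|c_j|=\beta_j{\rm Var}(x_j)\ge\beta_j(1-Q_\ell)v_j$. Lemma~\ref{lem:leaf} now yields
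\[
e_{r+\ell}\ge\tfrac12\,e_r\,\E\sum_j\beta_j^2(1-Q_\ell)^2-C_\ell\,e_r^{3/2}.
\]
Letting $r\to\infty$, we get $\E\sum_j\beta_j^2(1-Q_\ell)^2\le2$.

If $h'$ is the field that the side clauses exert on $o$, then $\beta_j\ge\gamma_j(1-Q_1)e^{-|h'|}/(4e)$. The factors $1-Q_1$, $1-Q_\ell$ and $e^{-|h'|}$ have all their negative moments, uniformly in $\ell$. Since $\gamma_j\le1$, H\"older's inequality along a typical path gives $\chi_\ell\le C_\eps(2\Lambda(K-1))^{\eps\ell}$ for every $\eps\in(0,1)$.
\end{proof}

\section{The table}\label{app:table}

Fix a non-reconstructible $\pi$ and $\theta>0$. \emph{Discard} each clause independently with probability $\theta$. A discarded clause sends each of its variables an independent field with the law of $u$, as in the interpolation method \cite{FL}. The component of the root then has the same messages and spins, in law, as it has inside the full tree.

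Resampling the message at a variable $j$ of depth $\ell$ changes $q_o$ by at most $\gamma_j$. By the Efron--Stein inequality and Lemma~\ref{lem:KS},
\[
\E\,{\rm Var}(q_o\mid\text{first $\ell$ levels and their fields})\le(1-\theta)^\ell\chi_\ell\to0 .
\]
So the messages are functions of the retained tree and its fields, a property called endogeny \cite{AB}. We may approximate $h_j$ in probability, to any accuracy, by an $\tilde h_j$ that depends only on finitely many levels below $j$ and on fields rounded to finitely many values.

Compute the clause messages $\tilde u$ from $\tilde h$. Let $m_v$ be the spin law whose log-odds is the signed sum of all the $\tilde u$ and rounded fields entering $v$. Let $\tilde\mu_a$ be the law of $K$ independent spins with fields $\tilde h$, conditioned on satisfying $a$.

The \emph{type} of an edge is the pair of non-backtracking unfoldings on its two sides, to a fixed depth, with their signs and rounded fields. We take the depth large enough that an edge type determines $m_v$, and that the $K$ types of a clause determine $\tilde\mu_a$. Its \emph{lower part} is the unfolding on the variable side.

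Fix $\eps_0>0$. A retained clause is \emph{usable} if its types belong to a chosen finite list and there is a positive law $\mu_a$, with marginals $m_v$, such that:
\begin{enumerate}
\item[(i)] its pair marginals are within a factor $e^{\pm\eps_0}$ of those of $\tilde\mu_a$;
\item[(ii)] given any one spin, it is within total variation distance $\eps_0$ of $\tilde\mu_a$.
\end{enumerate}
As the accuracy improves and the list grows, a retained clause is usable with probability tending to one. Indeed, the marginals $\tilde\mu_{a,v}$ approach $m_v$, and for small $\eps'$ we can take
\[
\mu_a=(1-\eps')\tilde\mu_a+\eps'\bigotimes_v\frac{m_v-(1-\eps')\tilde\mu_{a,v}}{\eps'} .
\]
From now on we keep only the edge types that occur in usable clauses. There are finitely many, and they give bounded degrees. Variables with no such half-edge receive a fair spin.

Make each usable clause active independently with probability $t\le1-\theta$, and put on the active tree the Markov law with marginals $m_v$ and $\mu_a$. We call this the \emph{planted tree}.

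Let $\mathsf L=(\mathsf L^s_\tau)$ be any family of channels from a spin $s$, indexed by edge types. Define $\cR\mathsf L$ as follows. Generate one level of the planted tree below a free half-edge of type $\tau$ and spin $s$. Reveal its graph and types, and observe each child independently through $\mathsf L$. Put
\[
d(\mathsf L)=\E\max_\tau\Delta(\mathsf L_\tau^+,\mathsf L_\tau^-).
\]
The expectation is over the lower part generated by the retained tree, and the maximum is over the types with that lower part. An empty maximum is zero.

\begin{lemma}\label{lem:contract}
There are $\ell,r_0,C_1$ such that, for all sufficiently accurate tables and all $t$,
\[
d(\cR^\ell\mathsf L)\le d(\mathsf L)/24+C_1d(\mathsf L)^2,\qquad d(\cR^{r_0}{\rm id})\le1/(24C_1).
\]
In particular, $d(\cR^{r_0+i\ell}{\rm id})\le12^{-i}$.
\end{lemma}

\begin{proof}
Choose $\ell$ with $C_0(1-\theta)^\ell\chi_\ell\le1/100$. The spins on an active path have the law $\prod\mu_a/\prod m_v$, with pair marginals in the numerator and interior variables in the denominator. By (i), up to fields at its ends and a factor $e^{O(\ell\eps_0)}$, this is the BP chain with side messages $\tilde h$ and $\tilde u$. Its coefficient $\gamma$ is thus at most $\tilde\gamma_j+O(\ell\eps_0)$. Here $\tilde\gamma_j$ depends only on the side subtrees, and it tends to $\gamma_j$ in probability as the table improves.

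Apply Lemma~\ref{lem:leaf} given the top $\ell$ levels, and bound each leaf by the maximum over the types with its lower part. The resulting bound involves only the retained tree below the root, so it also bounds the maximum at the root. Different leaves have independent subtrees, and these are independent of $\tilde\gamma_j$ for the leaf $j$ itself. Taking expectations gives the first inequality. We may take $C_1=1+C_0\E n_\ell^6$, where $n_\ell$ is the size of level $\ell$. This does not depend on the table.

Now choose $r_0$ with $\E\|P^1_{r_0}-P^0_{r_0}\|_{\rm TV}\le1/(50C_1)$. By (ii), each active clause transmits the spin of its parent within distance $\eps_0$ of the kernel given by the $\tilde h$ of its children. These kernels converge to the BP kernels. Omitting inactive branches only loses information. This gives the second inequality.
\end{proof}

\section{Relative entropy of the rewiring dynamics}\label{app:entropy}

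We prove Proposition~\ref{prop:rewire} by the relative entropy method \cite{Holley,Yau}. We may draw the variables of each clause with replacement, since no repetition occurs with probability bounded away from zero.

Rematching slots to half-edges of the same type preserves all the unfoldings, by induction on their depth. Given the types, the formula is therefore a uniform type-respecting matching, as in Ref.~\cite{BC}. We condition on the types, whose frequencies converge in probability. Given the schedule, $G$ is uniform at every step, and the forward process attaches each activated clause to uniform free half-edges.

At a given step, let $\nu$ be the law of the state, and let $t$ be the probability that a usable clause is active. Define
\[
\cK=\E\ln\frac{\nu(G,\sigma\mid\cA)}{P^*_\cA(G,\sigma)}\ge0 .
\]
Initially $\cK=0$. Let $\cL$ be the empirical law of the rooted neighborhoods of $(G,\sigma)$, with their types and spins, and let $\cL^*$ be the law of the planted tree. Write $\|\cdot\|_n$ for total variation at depth $n$.

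In the planted model, changing one spin, one pattern or one matching choice affects $O(1)$ neighborhoods. Azuma's inequality gives Gaussian tails at speed $N$ for each local frequency, around its value in $\cL^*$ up to $o(1)$. The entropy inequality then gives
\begin{equation}\label{eq:conc}
\E\|\cL-\cL^*\|_n^2\le C_n\cK/N+o(1).
\end{equation}

The chain rule describes the effect of each move on $\cK$.
\begin{itemize}
\item A block update at $v$ lowers it by $\delta_v$, the relative entropy of $\nu$ with respect to the updated law.
\item Deactivating $a$ lowers it by $\kappa_a\ge0$. This is the conditional relative entropy of the attachment of $a$, given $(G-a,\sigma)$, with respect to the planted attachment rule.
\item Activating $a$ raises it by at most $-\E\ln W_a$. Here $W_a$ is the likelihood ratio of the planted attachment to the uniform one, averaged under the old weight given the spins outside the $K$ blocks. Note that $W_a\ge\min\mu_a$.
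\end{itemize}
Let $\bar\delta$ be the average of $\delta_v$, and set $\bar\kappa=\E\sum_{a\in\cA}\kappa_a/M'$ and $\bar c=-(1-\theta)\E\sum_{a\notin\cA}\ln W_a/M'$. By convexity, one step changes $\cK$ by at most
\begin{equation}\label{eq:balance}
\big[\bar c-\theta\bar\kappa-(T-1)\bar\delta\,\big]/T .
\end{equation}

\begin{lemma}\label{lem:balance}
There is a $C$, depending only on the table and $\theta$, with the following property. For every $\eps>0$ there are $r,T$ such that, for all large $N$ and at every step,
\[
\bar c\le\theta\bar\kappa+(T-1)\bar\delta+C\cK/N+\eps .
\]
\end{lemma}

\begin{proof}
We will fix a small $\eta\le1/(24C_1)$ below. By Lemma~\ref{lem:contract}, choose $r_1$ with $d(\cR^{r_1}{\rm id})\le\eta/2$ for all $t$.

Let $\mathsf L^s_\tau$ be the law, under $\cL$, of the tree hanging from a free half-edge of type $\tau$ and spin $s$. Let $\hat m_\tau$ be the spin frequencies of these half-edges. Write $d_n$ for $d(\mathsf L)$ when we observe the graph down to depth $n$ and the spins at depth $n$. Call $\cL$ \emph{good} if $\|\cL-\cL^*\|_{r_1}$ is below a small constant. We choose it so that $d_{r_1}\le\eta$ and $\hat m_\tau\ge m_\tau/2$ on this set. By Eq.~\eqref{eq:conc}, the other states contribute at most $C\cK/N+o(1)$ to $\bar c$.

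Fix $r>r_1$ and suppose that no $T$ works. The inequality then fails along a sequence with $N,T\to\infty$. Since $\bar c$ is bounded above, $\bar\delta\to0$. Pass to a subsequence along which $t$ converges and $\cL$ converges in law to a random measure on trees. We may assume that the boundary of the good set has probability zero. Consider a good limit $\cL$. In the three steps below, the constants $C$ do not depend on $\eta,r_1,r$.

\emph{Step 1: local equilibrium.} For a block, the factorials in Eq.~\eqref{eq:planted} act in the limit as one-spin fields that depend continuously on $\cL$. So the limiting block law is a Markov field on the ball. A block update does not change the limit $\cL$, and Pinsker's inequality with $\bar\delta\to0$ shows that it leaves $\cL$ invariant. Hence the block law is the true conditional law under $\cL$. By its Markov property,
\begin{equation}\label{eq:mono}
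d_n\le d_{r_1}\le\eta\qquad(r_1\le n\le r).
\end{equation}

\emph{Step 2: independence of the branches.} Let $w_c$ be the frequency of the usable clause type $c=(\tau_1,\dots,\tau_K)$, and let $\cL_c$ be the law of the $K$ trees hanging from an active clause of that type. Put
\[
\kappa(\cL)=t\sum_cw_c\,H^2\Big(\cL_c,\ \sum_s\mu_c(s)\bigotimes_j\mathsf L^{s_j}_{\tau_j}\Big),\qquad
\zeta=\kappa(\cL)+\|\cL-\cL^*\|_1^2 .
\]
The second argument of $H^2$ is what the planted attachment rule produces. Apply data processing to $\bar\kappa$, keeping only the empirical law, the clause type and finite parts of the $K$ trees. Relative entropy dominates $H^2$, which is lower semicontinuous. Thus $\E[\kappa(\cL);\text{good}]\le\liminf\bar\kappa$.

Take a uniform half-edge of type $\tau$. If it is free, its variable side has law $\sum_s\hat m_\tau(s)\mathsf L^s_\tau$. If it is attached, the definition of $\kappa(\cL)$ compares its variable side with $\sum_sm_\tau(s)\mathsf L^s_\tau$, and its clause side with a conditionally independent planted clause. So, up to an error $C\zeta$ in $H^2$, the branch across any half-edge can be resampled given the spin alone. It is left empty, or filled with a planted clause whose children carry independent trees from $\mathsf L$.

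Resample the boundedly many branches of a variable in turn. The joint law of its type and spin is controlled by $\|\cL-\cL^*\|_1$. This gives $H^2(\mathsf L_\tau^s,(\cR\mathsf L)_\tau^s)\le C\zeta$, and iteration gives the same bound for $\cR^\ell$. The triangle inequality for $H$, Lemma~\ref{lem:contract} and Eq.~\eqref{eq:mono} now yield
\[
d_{n+\ell}\le6\big(d_n/24+C_1d_n^2\big)+C\zeta\le d_n/2+C\zeta\qquad(r_1\le n\le r).
\]
Taking $r=r_1+i\ell$, we conclude that $d_r^2\le\eta\,(C\zeta+2^{-i})$.

\emph{Step 3: the cost of an activation.} The new clause picks $K$ independent free half-edges, and the conditional law factorizes over their blocks in the limit. Let $\xi_j$ be the conditional law of the $j$-th spin. Then
\[
W=\sum_s\mu_a(s)\prod_j\frac{\xi_j(s_j)}{\hat m_{\tau_j}(s_j)} .
\]
The $\xi_j$ are independent. By Step~1, they have means $\hat m_{\tau_j}$ and variances at most $Cd_r$. So $\E W=1$, and $-\E\ln W\le C\,{\rm Var}\,W$ because $W\ge\min\mu_a$. Expand $W$ in the deviations $\xi_j-\hat m_{\tau_j}$. Since $\mu_a$ has marginals $m_{\tau_j}$, the linear terms have coefficients $O(\|\cL-\cL^*\|_1)$. Every other nonconstant term contains two independent deviations. Therefore
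\[
-\E\ln W\le C\big(\|\cL-\cL^*\|_1^2+d_r^2\big)\le C\|\cL-\cL^*\|_1^2+C\eta\,\kappa(\cL)+C2^{-i}.
\]

Choose $\eta$ with $C\eta\le\theta$, and then $i$ with $C2^{-i}\le\eps/2$. Averaging over $\cL$ and using Eq.~\eqref{eq:conc} contradicts the assumed failure.
\end{proof}

There are $O(TN)$ steps, each of bounded cost. Eq.~\eqref{eq:balance}, Lemma~\ref{lem:balance} and Gronwall's inequality give $\cK\le C'\eps N$ at the end, with $C'$ independent of $\eps,r,T$. By Eq.~\eqref{eq:conc}, the final local statistics are as close as we wish to those of the planted tree, with probability as close to one as we wish.

At the end, $t\ge1-2\theta$. In the planted tree, a clause is discarded, unusable, inactive or violated with probability at most $4\theta$, provided the table is accurate enough. Removing clauses can only shrink $V_R$. So the root lies in $V_R$ with probability at most $2\E p^{(R)}+\delta/2$, again for an accurate table. Taking $4\theta\,2^K<\delta$ proves Proposition~\ref{prop:rewire}. \qed

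\section{The decimation succeeds}\label{app:dec}

We prove Proposition~\ref{prop:dec}. We need two standard expansion bounds. For a fixed set $W$ of $w=yN$ variables, let $Y=\sum_a(|a\cap W|-1)^+$. Then $\E y^{-Y}\le\exp(2^K\alpha w)$. There are at most $(e/y)^w$ such sets. A union bound shows that, for fixed $\gamma>0$ and with probability tending to one,
\begin{equation}\label{eq:expand}
Y<(1+\gamma)|W|\qquad\text{whenever}\quad0<|W|\le e^{-C/\gamma}N,
\end{equation}
where $C$ depends only on $K$.

Similarly, for fixed $y$, a Chernoff bound shows that every set of at most $yN$ variables meets at most $Cy\ln(e/y)N$ clauses. For small $y$, the set and its neighbors then contain at most $y^{3/4}N$ variables. All of $U$ lies within distance $R$ of $Z$, so
\[
|U|\le\xi^{(3/4)^R}N=\exp\big(-2^{-R_0}(3/2)^R\big)N .
\]
For large $R$, Eq.~\eqref{eq:expand} therefore applies to all subsets of $U$ with $\gamma=1/(6(R+1))$.

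Below, true and false refer to $\sigma$. Every clause of the reduced formula has at least two variables. Moreover, a reduced clause of length two with a false variable $j$ has a true variable $i$ with $t(i)>t(j)$. To check both claims, consider the three kinds of surviving clause.
\begin{itemize}
\item A clause outside $\Phi_0$ keeps all its $K\ge3$ variables.
\item A clause of $\Phi_0$ with at least two true literals keeps all of them.
\item A clause of $\Phi_0$ supported by $i\in U$ either contains some $j$ with $t(j)<t(i)$, which lies in $U$, or is entirely contained in $V_R\subset U$.
\end{itemize}

Suppose the pure literal rule stops at a nonempty formula. Let $W$ be its set of variables, $k_a\ge2$ its clause lengths and $d_i\ge2$ its degrees. Its excess is
\[
X=\sum_a(k_a-1)-|W|=\tfrac12\sum_a(k_a-2)+\tfrac12\sum_i(d_i-2).
\]
Every variable has a false occurrence; choose one. If that clause has length two, make its other variable the parent. Since $t$ increases toward the parent, this defines a forest with at most $R+1$ levels.

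The forest has at most $\sum_{k_a\ge3}k_a\le3\sum_a(k_a-2)$ roots, and the variable $i$ has at most $d_i-1$ children. So it has at most $3\sum_a(k_a-2)+\sum_i(d_i-2)\le6X$ leaves. Hence $|W|\le6(R+1)X$, which contradicts Eq.~\eqref{eq:expand}. All the steps take linear time. \qed

\section{The threshold on finite formulas}\label{app:graph}

Refs.~\cite{WYYZb,GSZ} define non-reconstruction on the formula itself. In a uniform solution, revealing the spins at distance at least $r$ from a uniform variable must change its marginal by a vanishing amount on average, as $N\to\infty$ and then $r\to\infty$. Their threshold is the first onset of reconstruction among satisfiable densities.

Suppose that, throughout an interval $I$ of densities, formulas are satisfiable with high probability and non-reconstructible in this sense. We show that $\alpha_d\ge\inf I$, by a standard cavity argument (compare Ref.~\cite{COP}). Choose $M$ uniformly with $M/N\in I$. Let $\pi_\Phi$ be the empirical law, over literals, of the probability of being false in a uniform solution.

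If $\pi_\Phi$ gives mass at least $y$ to $[1-e^{-L},1]$, then with probability at least $y^K-o(1)$ the next clause keeps at most a fraction $Ke^{-L}$ of the solutions. Such a loss can occur for at most $1+N\ln2/(L-\ln K)$ values of $M$. By symmetry, every subsequential limit $(\alpha,\pi)$ of $(M/N,\pi_\Phi)$ has $\pi((0,1))=1$ almost surely.

Any fixed number of uniform variables are far apart, so non-reconstruction makes their spins asymptotically independent. Delete the depth-$r$ neighborhood of a uniform variable, keeping its boundary. Given the deleted tree, the remainder $\Phi^-$ is a random formula of the same kind, up to a bounded change of density in the law of $M$. The boundary variables are uniform in it. Their joint law is therefore asymptotically a product, with marginals drawn independently from $\pi_{\Phi^-}$.

Restoring the tree reweights this law, with a normalization that is bounded below in probability. Independence for one additional variable shows that $\pi_\Phi$ and $\pi_{\Phi^-}$ have the same limit. Thus, given $(\alpha,\pi)$, the solution measure on the neighborhood converges to the tree measure with independent boundary messages of law $\pi$. The case $r=1$ shows that $\pi$ is almost surely a fixed point. Letting $r\to\infty$ shows that it is almost surely non-reconstructible. Hence $\alpha_d\ge\inf I$, and Theorem~\ref{thm:main} also crosses the threshold defined on finite formulas.

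\end{document}
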